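\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand\Q{\mathbb{Q}}
\newcommand\Qb{\bar{\mathbb{Q}}}
\newcommand\Fb{\bar{\mathbb{F}}_p}
\newcommand\CC{\mathbb{C}}
\newcommand\Cp{\mathbb{C}_p}
\newcommand\cO{\mathcal{O}}
\newcommand\cA{\mathcal{A}}
\newcommand\cF{\mathcal{F}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cL{\mathcal{L}}
\newcommand\fG{\mathfrak{G}}
\newcommand\End{\mathrm{End}}
\newcommand\Lie{\mathrm{Lie}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\Fil{\mathrm{Fil}}
\newcommand\dR{\mathrm{dR}}

\begin{document}
\title{Transcendence of Rapoport--Zink Periods and Complex Multiplication}
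\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a $p$-adic form of the theorems of Schneider and Cohen--Shiga--Wolfart: an abelian variety over $\Qb$ with good reduction has an algebraic crystalline period point exactly when it has complex multiplication. We extend this to subvarieties of Siegel modular varieties, and we confirm an expectation of Jiang and Shankar on formal complex multiplication.
\end{abstract}

This paper determines which abelian varieties over $\Qb$ have a $p$-adic period point that is algebraic over $\Q$. The complex form of the question was answered for elliptic curves by Schneider \cite{Sc}: if $\tau$ and $j(\tau)$ are both algebraic, then $\tau$ is imaginary quadratic. Cohen \cite{Co} and Shiga--Wolfart \cite{SW} extended this to abelian varieties of any dimension, and Ullmo and Yafaev \cite{UY} deduced a characterization of special subvarieties.

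On the $p$-adic side, the upper half space is replaced by the period domains of Drinfeld, Gross--Hopkins \cite{GH} and Rapoport--Zink \cite{RZ}. The role of the Betti lattice is taken by the endomorphisms of the special fibre, following Andr\'e (\cite{An03} Chapter I, Section 5.3; see also Ancona--Fr\u{a}\c{t}il\u{a} \cite{AF}). Howe \cite{Ho} and Howe--Klevdal \cite{HK} proved a local analogue of Schneider's theorem. It concerns Hodge--Tate periods and transcendence over a $p$-adic field, and it detects complex multiplication of the $p$-divisible group. It does not detect complex multiplication of the abelian variety. A special case of the global statement for elliptic curves appears as an expectation in the recent preprint \cite{JS} of Jiang and Shankar.

Our result is the global statement in every dimension. Let $A_{/\Qb}$ be an abelian variety with good reduction $A_{0/\Fb}$ at the place given by an embedding $\Qb\subseteq\Cp$. The space $H=H^1_\dR(A/\Qb)\otimes\Cp$ is the crystalline cohomology of $A_0$, so $\End(A_0)\otimes\Qb$ acts on it. The period point of $A$ is the Hodge subspace
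$$\Fil=H^0(A,\Omega^1)\otimes\Cp\subseteq H.$$
We call it \emph{algebraic} if it is the kernel of an element of $\End(A_0)\otimes\Qb$. When $A_0$ is supersingular, this algebra is $M_{2g}(\Qb)$ in a suitable basis of $H$, and the condition says that $\Fil$ is a $\Qb$-point of the Grassmannian in that basis.

\begin{theorem}\label{Th1}
The period point of $A$ is algebraic if and only if $A$ has complex multiplication.
\end{theorem}

There is no restriction on $p$, on ramification, or on the Newton polygon of $A_0$. In Section 5 we prove this theorem together with a version for subvarieties, Theorem \ref{Th3}: a subvariety of a Siegel modular variety which is bi-algebraic over $\Qb$ for the $p$-adic period map is special.

The complex proofs apply W\"ustholz's analytic subgroup theorem \cite{Wu} to a nonzero period, that is, to a logarithm of the origin. That theorem has a $p$-adic version (see \cite{FP}), but two obstacles prevent one from repeating the complex argument.
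\begin{enumerate}
\item The $p$-adic exponential has no periods. We replace the period by an abelian subvariety $C$ of a power of $A_0$. Algebraicity of $\Fil$ gives an invariant differential over $\Qb$ which has a single valued primitive on the whole tube of $C$. Since $C$ is proper with trivial normal bundle, few conditions suffice to make an auxiliary function small on a closed tube (Section 2). Philippon's zero estimate \cite{Ph} then produces an endomorphism in characteristic zero (Section 3). Bounding sections on the neighbourhoods of a proper subvariety through its normal bundle is a classical device; see Hartshorne \cite{Ha}, and Bost \cite{Bo} for its relation with Diophantine algebraicity criteria.
\item A bi-algebraic subvariety is a fibre of a product of Shimura varieties, and one has to show that the point defining the fibre is special. Here the $\Qb$-structure comes from characteristic $p$, and it is not evident that it respects this product. We work instead with the intersection of all the Hodge subspaces along the subvariety (Section 4). This intersection is defined over $\Qb$ both for the de Rham structure and for the structure coming from $A_0$.
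\end{enumerate}
In Section 5 we also translate the result to Shimura varieties with $p$-adic uniformization, and we finish with the problem of Jiang and Shankar. Abelian varieties are used at every step, and we prove nothing about Shimura varieties that are not of abelian type.

\medskip
\noindent\textbf{Notations}: We fix a prime $p$ and embeddings of $\Qb$ into $\CC$ and $\Cp$. Reduction always refers to the place defined by the second embedding, and it is denoted by a subscript $0$. For an abelian variety $X_{/\Fb}$ we write $H^1(X)$ for its first rigid cohomology group, with scalars extended to $\Cp$. It agrees with crystalline cohomology (\cite{Be} Section 1). If $A_{/\Qb}$ has good reduction, we have the functorial identification $H^1(A_0)=H^1_\dR(A/\Qb)\otimes\Cp$ (\cite{BO}, \cite{Be}). We write $\Gr(V)$ for the variety of all linear subspaces of $V$, and $\End^0=\End\otimes\Q$.

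An abelian variety $A$ of dimension $g$ has complex multiplication if $\End^0(A)$ contains a commutative semisimple algebra of dimension $2g$. In characteristic zero this holds exactly when its Mumford--Tate group is commutative.

\tableofcontents

\section{Algebraic subspaces of crystalline cohomology}

Let $A_{/\Qb}$ be an abelian variety of dimension $g$ with good reduction, and let $H$ and $\Fil$ be as above. Denote by $R\subseteq\End_{\Cp}(H)$ the $\Qb$-span of the operators $\phi^*$ with $\phi\in\End(A_0)$. It is a quotient of the opposite algebra of $\End(A_0)\otimes\Qb$, hence it is semisimple. So we can write
$$R=\prod_i\End_{\Qb}(V_i),\qquad H=\bigoplus_iV_i\otimes_{\Qb}N_i,$$
where the $V_i$ are $\Qb$-vector spaces and the $N_i$ are nonzero $\Cp$-vector spaces. Set $\cF=\prod_i\Gr(V_i)$, a projective scheme over $\Qb$. The map $(W_i)\mapsto\bigoplus_iW_i\otimes N_i$ identifies $\cF_{\Cp}$ with a closed subscheme of $\Gr(H)$.

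\begin{definition}\label{1.1}
A subspace of $H$ is algebraic if it belongs to $\cF(\Qb)$, or equivalently if it is the kernel of an element of $R$. A closed subvariety of $\Gr(H)$ is $A_0$-rational if it is the base change to $\Cp$ of a closed subvariety of $\cF$.
\end{definition}

Any intersection of algebraic subspaces is algebraic. Both notions depend only on $A_0$ up to isogeny. They do not refer to the $\Qb$-structure $H^1_\dR(A/\Qb)$ of $H$, for which $\Fil$ is always rational.

If $A_0$ is supersingular, then $\End^0(A_0)$ is central simple over $\Q$ of dimension $4g^2$. Hence $R=\End(V)$ and $H=V\otimes\Cp$ for a $\Qb$-structure $V$ which is unique up to a scalar, and $\cF=\Gr(V)$.

In $p$-adic uniformization, the period domain lies in a flag variety of a reductive group over $\Q$. The next lemma shows that this gives the same notion of algebraicity. We let the units of $\End^0(A_0)$ act on $H$ by $\gamma\mapsto(\gamma^{-1})^*$.

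\begin{lemma}\label{1.2}
Let $I$ be a connected reductive $\Q$-subgroup of the unit group of $\End^0(A_0)$. Suppose that a cocharacter $\mu$ of $I_{\Cp}$ has two weights on $H$, and that $\Fil$ is one of its weight spaces. Then the orbit $I(\Cp)\cdot\Fil$ is $A_0$-rational. A point of this orbit is algebraic if and only if its stabilizer, which is a parabolic subgroup of $I_{\Cp}$, is defined over $\Qb$.
\end{lemma}

\begin{proof}
The cocharacter $\mu$ is conjugate under $I(\Cp)$ to a cocharacter $\mu'$ defined over $\Qb$. The corresponding weight space $W$ of $\mu'$ is an eigenspace of $\mu'(2)\in R$ for a rational eigenvalue, so $W\in\cF(\Qb)$. Its stabilizer $P$ contains one of the two opposite parabolic subgroups attached to $\mu'$, hence it is parabolic. The action of $I$ on $\cF$ is defined over $\Qb$, so the orbit map is a closed immersion $I_{\Qb}/P\rightarrow\cF$. As $P$ is its own normalizer, $I_{\Qb}/P$ is the variety of conjugates of $P$.
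\end{proof}

\section{Tubes around abelian subvarieties}

In this section $A_{/\Qb}$ is an abelian variety of dimension $n$ with good reduction, and $C\subseteq A_0$ is an abelian subvariety of dimension $b\geq1$. We put $c=n-b$.

Choose a number field $K$, with the place $v$ induced by $\Qb\subseteq\Cp$, such that $A$ comes from an abelian scheme $\cA$ over the localization $\cO_{K,(v)}$, and $C$ is defined over the residue field $k$. Let $\cO$ be the integer ring of $K_v$ and let $\varpi$ be a uniformizer. We also write $\cA$ for its base change to $\cO$.

Now replace $K$ by an extension in which $v$ ramifies. Then $\cO/\varpi^2$ is an algebra over the former residue field. By base change from that field, we obtain a closed subscheme
$$C_1\subseteq\cA\otimes\cO/\varpi^2$$
which is smooth over $\cO/\varpi^2$, lifts $C$, and contains the zero section.

Let $\fG$ be the $\varpi$-adic completion of the dilatation of $\cA$ along $C$ (\cite{BLR} Section 3.2). It has the following local description. On a small affine open subset $\mathrm{Spec}(S)$ of $\cA$ meeting $C$, the ideal of $C_1$ is $(\varpi^2,f_1,\ldots,f_c)$, where $\varpi,f_1,\ldots,f_c$ is a regular sequence. Over this subset, $\fG$ is given by the completion of
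$$S[f_1/\varpi,\ldots,f_c/\varpi]=S[y_1,\ldots,y_c]/(\varpi y_i-f_i).$$
The formal scheme $\fG$ is flat and quasi-compact over $\cO$. Its generic fibre is the closed tube $|f_i|\leq|\varpi|$. This is contained in the open tube $]C[$, which consists of all points of the rigid space of $A_{K_v}$ that reduce into $C$.

Define $\cJ\subseteq\cO_\fG$ by requiring that $\varpi\cJ$ be generated by the ideal of $C_1$. Locally $\cJ=(\varpi,y_1,\ldots,y_c)$, and $\cO_\fG/\cJ=\cO_C$. We fix a relatively very ample line bundle $\cL$ on $\cA$ over $\cO_{K,(v)}$ and use the same letter for its pullbacks.

\begin{lemma}\label{2.1}
There is a constant $\kappa$ such that for all integers $d,J\geq1$,
$$\log\#H^0(\fG,\cL^d/\cJ^J\cL^d)\leq\kappa\, d^{\,b}J^{\,n-b+1}.$$
\end{lemma}

\begin{proof}
The special fibre of $\fG$ is locally the spectrum of $\cO_C[y_1,\ldots,y_c]$. Hence $\varpi,y_1,\ldots,y_c$ is a regular sequence, and $\cJ^i/\cJ^{i+1}=\mathrm{Sym}^i(\cJ/\cJ^2)$.

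A change of generators $f_i'=\sum_ju_{ij}f_j+\varpi^2g_i$ gives $y_i'=\sum_ju_{ij}y_j+\varpi g_i$. So we have an exact sequence
$$0\rightarrow\cO_C\cdot\varpi\rightarrow\cJ/\cJ^2\rightarrow\mathcal{N}^\vee\rightarrow0,$$
where $\mathcal{N}^\vee$ is the conormal bundle of $C$ in $\cA_k$. This bundle is trivial, because $C$ is a smooth subgroup. It follows that $\cO_\fG/\cJ^J$ is a successive extension of
$$\sum_{i<J}\binom{i+c}{c}=\binom{J+c}{c+1}\leq J^{c+1}$$
copies of $\cO_C$. Finally $\dim_kH^0(C,\cL^d)=d^{\,b}\dim_kH^0(C,\cL)$, since $\cL$ is ample on the abelian variety $C$. The lemma follows from the left exactness of $H^0$.
\end{proof}

Since $C_1$ contains the zero section, we have $f_i(0)\in\varpi^2\cO$. So the zero section lifts to $\fG$, and sections of $\cJ$ take values in $\varpi\cO$ along it.

\begin{lemma}\label{2.2}
Let $F$ be a section of $\cJ^J$ on an open subset of $\fG$ containing the zero section. If $\partial_1,\ldots,\partial_t$ are invariant vector fields in $p\,\Lie(\cA)$, then $(\partial_1\cdots\partial_tF)(0)\in\varpi^J\cO$.
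\end{lemma}

\begin{proof}
For $\partial\in\Lie(\cA)$ we have $\varpi\partial(y_i)=\partial f_i\in S$. Hence $\varpi\partial$ is a derivation of $\cO_\fG$. As $\varpi^2$ divides $p$, the derivation $p\partial$ maps $\cO_\fG$ into $\varpi\cO_\fG\subseteq\cJ$. By the Leibniz rule it preserves $\cJ^J$.
\end{proof}

\begin{lemma}\label{2.3}
Let $\omega\in H^0(A_K,\Omega^1)$ have zero image in $H^1(C)$. After multiplying $\omega$ by a power of $p$, we can find $z\in H^0(\fG,\cO_\fG)$ with $dz=\omega$ and $z(0)=0$.
\end{lemma}

\begin{proof}
The variety $C$ is proper and $\cA$ is smooth over $\cO$. So the rigid cohomology of $C$ is by definition the de Rham cohomology of $]C[$, and the map $H^1(A_0)\rightarrow H^1(C)$ is induced by restriction of forms (\cite{Be} Section 1). The sequence
$$H^0(\,]C[\,,\cO)\xrightarrow{\ d\ }H^0(\,]C[\,,\Omega^1)^{d=0}\rightarrow H^1_\dR(\,]C[\,)$$
is exact. Hence $\omega=dz$ for a rigid function $z$ on $]C[$, and we can assume that $z(0)=0$. As $\fG$ is quasi-compact, the restriction of $z$ to its generic fibre lies in $H^0(\fG,\cO_\fG)[1/p]$.
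\end{proof}

\section{Construction of endomorphisms}

We first recall the case of Philippon's zero estimate that we need. It is \cite{Ph} Th\'eor\`eme 2.1, with the set of points reduced to the origin and with equal partial degrees.

\begin{proposition}\label{3.1}
Let $A\subseteq\mathbb{P}^N$ be a complex abelian variety and let $G=A\times\mathbb{G}_a\subseteq\mathbb{P}^N\times\mathbb{P}^1$. There is a constant $\kappa'$ with the following property. Let $W\subseteq\Lie(G)$ be a linear subspace and let $d,T\geq1$. Suppose that a form of bidegree $(d,d)$ is not identically zero on $G$ and vanishes at the origin to order $>T$ along $W$. Then there is a connected algebraic subgroup $G'\neq G$ such that
$$T^{\dim W/(W\cap\Lie(G'))}\leq\kappa'\,d^{\,\dim G/G'}.$$
\end{proposition}

\begin{proposition}\label{3.2}
Let $A_{/\Qb}$ have good reduction, and suppose that $\omega\in H^0(A,\Omega^1)$ has nonzero restriction to every nonzero abelian subvariety of $A$. Then $\omega$ has nonzero image in $H^1(C)$ for every nonzero abelian subvariety $C$ of $A_0$.
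\end{proposition}

\begin{proof}
Suppose that the image is zero for some $C\neq0$. We use the notations of Section 2, with $\omega$ defined over $K$, and we take $z$ as in Lemma \ref{2.3}. The implied constants below do not depend on the parameter $d$.

\emph{Coordinates.} Choose a basis $X_0,\ldots,X_N$ of $H^0(\cA,\cL)$ over $\cO_{K,(v)}$ such that $X_0$ generates $\cL$ along the zero section and the other $X_i$ vanish there. Put $x_i=X_i/X_0$. After renumbering, $x_1,\ldots,x_n$ are algebraically independent on $A$.

Let $\partial_1,\ldots,\partial_n$ be a basis of $\Lie(A_K)$. These vector fields preserve the ring $K[x_1,\ldots,x_N]$ of the affine open subset $X_0\neq0$. After multiplying them by a positive integer, we have
$$\partial_j\in p\,\Lie(\cA),\qquad\partial_jx_i=Q_{ij}(x_1,\ldots,x_N),\qquad a_j:=\omega(\partial_j)\in\cO_K,$$
where the polynomials $Q_{ij}$ have coefficients in $\cO_K$. Note that $\partial_jz=a_j$.

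\emph{The auxiliary function.} For a large integer $d$, put
$$T=\lfloor d^{\,1+\frac1n+\frac1{4n^2}}\rfloor,\qquad J=\lfloor d^{\,1+\frac1n+\frac1{2n^2}}\rfloor.$$
Consider the polynomials $P\in\mathbb{Z}[x_1,\ldots,x_n,Z]$ of total degree at most $d$ in the $x_i$ and of degree at most $d$ in $Z$. They have $D=(d+1)\binom{d+n}{n}$ coefficients. Each of them defines a section
$$X_0^d\,P(x_1,\ldots,x_n,z)\in H^0(\fG,\cL^d).$$
There are $2^{TD}$ such polynomials with coefficients in $[0,2^T)$, and $TD\gg d^{\,n+2+1/n}$. On the other hand, $b\geq1$ and $J\geq d$, so Lemma \ref{2.1} gives
$$\log\#H^0(\fG,\cL^d/\cJ^J\cL^d)\leq\kappa\,d\,J^n\leq\kappa\,d^{\,n+2+\frac1{2n}}.$$
For large $d$, two of our polynomials therefore have the same image in this finite group. Let $P\neq0$ be their difference. Its coefficients have absolute value at most $2^T$. The function $F=P(x_1,\ldots,x_n,z)$ is a section of $\cJ^J$ on the open subset of $\fG$ where $X_0$ is invertible.

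\emph{Vanishing of the derivatives.} For $t\leq T$ and any indices $j_1,\ldots,j_t$, put $\gamma=(\partial_{j_1}\cdots\partial_{j_t}F)(0)$. On the polynomial ring over $\cO_K$ in the variables $x_1,\ldots,x_N,Z$, define the derivations
$$\delta_j=\sum_iQ_{ij}\frac{\partial}{\partial x_i}+a_j\frac{\partial}{\partial Z}.$$
Then $\gamma$ is the constant term of $\delta_{j_1}\cdots\delta_{j_t}P$. In particular $\gamma\in\cO_K$.

Fix a complex embedding of $K$, and call the sum of the absolute values of the coefficients of a polynomial its length. There is a constant $\kappa_1\geq1$ such that $\delta_j$ raises the total degree by at most $\kappa_1$, and multiplies the length by at most $\kappa_1$ times the degree. Hence every conjugate of $\gamma$ has absolute value at most
$$D\,2^T\bigl(\kappa_1(2d+\kappa_1T)\bigr)^T=e^{O(T\log T)}.$$
By Lemma \ref{2.2} we have $\mathrm{ord}_v(\gamma)\geq J$. If $\gamma\neq0$, this gives
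$$2^J\leq|\mathrm{Norm}_{K/\Q}(\gamma)|\leq e^{O(T\log T)},$$
which is false for large $d$. So all these numbers $\gamma$ are zero.

\emph{The zero estimate.} Let $G=A\times\mathbb{G}_a$, and let $W=\{(\partial,\omega(\partial))\}$, a hyperplane in $\Lie(G)$. The $\delta_j$ induce a basis of the invariant vector fields belonging to $W$. Hence $P$ vanishes at the origin to order $>T$ along $W$. It is not identically zero on $G$, because $x_1,\ldots,x_n,Z$ are algebraically independent. We extend scalars to $\CC$ and take $G'$ as in Proposition \ref{3.1}.

If $G'=0$, then $T^n\leq\kappa'd^{\,n+1}$, which is false for large $d$. If $G'\neq0$, then either $G'$ contains $0\times\mathbb{G}_a$, or $G'=A'\times0$ for a nonzero abelian subvariety $A'$. Such an $A'$ is defined over $\Qb$, so $\omega|_{A'}\neq0$. In both cases $\Lie(G')$ is not contained in the hyperplane $W$, and therefore
$$\dim W/(W\cap\Lie(G'))=\dim G/G'\geq1.$$
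This gives $T=O(d)$, which is again false for large $d$.
\end{proof}

\begin{corollary}\label{3.3}
Let $A_{/\Qb}$ have good reduction, let $\omega\in H^0(A,\Omega^1)$, and let $\Phi:X\rightarrow A_0$ be a homomorphism of abelian varieties over $\Fb$ with $\Phi^*\omega=0$ in $H^1(X)$. Then there are $e\in\End(A)$ and an integer $m\geq1$ such that $e^*\omega=m\omega$ and $e_0\circ\Phi=0$.
\end{corollary}

\begin{proof}
Let $B$ be the sum of all abelian subvarieties of $A$ on which $\omega$ restricts to zero, and let $\psi:A\rightarrow A'=A/B$ be the quotient. Then $A'$ has good reduction, and $\omega=\psi^*\omega'$ for a form $\omega'$ satisfying the hypothesis of Proposition \ref{3.2}.

Let $C\subseteq A_0'$ be the image of $\psi_0\circ\Phi$. The surjection $X\rightarrow C$ has a section up to isogeny, so $H^1(C)\rightarrow H^1(X)$ is injective. Thus $\omega'$ has zero image in $H^1(C)$, and $C=0$. Choose $\iota:A'\rightarrow A$ with $\psi\circ\iota=[m]$ for some $m\geq1$, and put $e=\iota\circ\psi$.
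\end{proof}

We now compare the two $\Qb$-structures. We identify $H^1_\dR(A/\Qb)\otimes\CC$ with $H^1(A(\CC),\CC)$, on which the Mumford--Tate group of $A$ acts.

\begin{theorem}\label{Th2}
Let $A_{/\Qb}$ have good reduction, and let $U\subseteq H^0(A,\Omega^1)$ be a $\Qb$-subspace. If $U\otimes\Cp$ is algebraic in the sense of Definition \ref{1.1}, then $U\otimes\CC$ is stable under the Mumford--Tate group of $A$.
\end{theorem}

\begin{proof}
Let $\mathcal{C}$ be the commutant of $\End(A)$ in $\End_{\Qb}(H^1_\dR(A/\Qb))$. The Mumford--Tate group commutes with $\End(A)$, so its complex points lie in $\mathcal{C}\otimes\CC$. It is therefore enough to prove that $\theta u\in U$ for all $\theta\in\mathcal{C}$ and $u\in U$.

Write $U\otimes\Cp=\ker\beta$, where $\beta=\sum_{i=1}^rb_i\phi_i^*$ with $b_i\in\Qb$ and $\phi_i\in\End(A_0)$. Put
$$\Phi=(\phi_1,\ldots,\phi_r):A_0\rightarrow A_0^r,\qquad\omega=(b_1u,\ldots,b_ru)\in H^0(A^r,\Omega^1).$$
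Then $\Phi^*\omega=\beta u=0$. Corollary \ref{3.3}, applied to $A^r$, gives $e\in\End(A^r)=M_r(\End(A))$ and $m\geq1$ with $e^*\omega=m\omega$ and $e_0\circ\Phi=0$.

Let $\theta$ act diagonally on $H^1_\dR(A^r/\Qb)$. It commutes with $e^*$, so $e^*(\theta\omega)=m\,\theta\omega$. Hence
$$m\,\beta(\theta u)=m\,\Phi^*(\theta\omega)=(e_0\circ\Phi)^*(\theta\omega)=0.$$
Thus $\theta u$ lies in $(U\otimes\Cp)\cap H^1_\dR(A/\Qb)=U$.
\end{proof}

\section{Period maps and monodromy}

Let $\mathbf{A}_g$ be the moduli space over $\Qb$ of $g$-dimensional abelian varieties with a polarization of fixed type and a full level structure of level at least $3$. Let $Z\subseteq\mathbf{A}_g$ be an irreducible closed subvariety over $\Qb$. Let $s\in Z(\Qb)$ be a smooth point, corresponding to an abelian variety $A$.

The Gauss--Manin connection trivializes the relative de Rham cohomology over the formal completion $\widehat{Z}_s$. The Hodge bundle then defines a formal period map
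$$\widehat{Z}_s\rightarrow\Gr(H^1_\dR(A/\Qb)).$$
Its power series converge near $s$, both over $\CC$ and over $\Cp$. Over $\CC$ they give the usual period map. When $A$ has good reduction, over $\Cp$ they give the crystalline period map with values in $\Gr(H)$ (\cite{BO}; \cite{An03} Chapter II).

Let $Y$ be the Zariski closure of the image of the formal period map, and put
$$U=\bigcap_{W\in Y(\Qb)}W\ \subseteq\ H^0(A,\Omega^1).$$

\begin{lemma}\label{4.1}
Let $\Omega$ be $\CC$ or $\Cp$. Then $Y_\Omega$ is the Zariski closure of the image of a small neighbourhood of $s$ under the period map over $\Omega$. Moreover $U\otimes\Omega$ is the intersection of all $W\in Y(\Omega)$.
\end{lemma}

\begin{proof}
Let $t$ be a system of parameters at $s$. In an affine chart, the ideal of $Y$ is the kernel of a homomorphism to $\Qb[[t]]$. This kernel commutes with extension of scalars, because $\Qb[[t]]\otimes\Omega\rightarrow\Omega[[t]]$ is injective. For the second claim, $Y(\Qb)$ is Zariski dense in $Y_\Omega$, and containing a given vector is a closed condition on $W$.
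\end{proof}

In the rest of this section we work over $\CC$. Let $h$ be the Hodge structure on $H^1(A(\CC),\Q)$, let $F^1$ be its Hodge subspace, and let $M$ be its Mumford--Tate group. Let $G\supseteq M$ be the generic Mumford--Tate group over the smooth locus of $Z$, and let $N$ be the identity component of the Zariski closure of the monodromy group. We use the following standard facts (\cite{An92} Theorem 1; \cite{Mo} Sections 2 and 3).
\begin{enumerate}
\item The group $G$ is connected reductive, and $N$ is a normal subgroup of $G^{\mathrm{der}}$.
\item The period map of the universal cover of the smooth locus of $Z$ takes its values in the orbit $N(\mathbb{R})^+\cdot h$.
\item The smallest special subvariety containing $Z$ is the image of $G(\mathbb{R})^+\cdot h$. Its dimension is that of $G(\CC)\cdot F^1$.
\end{enumerate}
The variety $Y_\CC$ is stable under monodromy, by analytic continuation. The orbit $N(\CC)\cdot F^1$ is closed, since the stabilizer of $F^1$ in the normal subgroup $N$ is parabolic. Together with (2), this gives
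\begin{equation}\label{4.2}
Y(\CC)=N(\CC)\cdot F^1.
\end{equation}
By (2), the Hodge structure at every point factors through the $\Q$-group $NM$. Hence $G=NM$.

\begin{proposition}\label{4.3}
If $U\otimes\CC$ is stable under $M$, then the smallest special subvariety containing $Z$ has dimension $\dim Y$.
\end{proposition}

\begin{proof}
By Lemma \ref{4.1} and (\ref{4.2}), $U_\CC=U\otimes\CC$ is the largest $N$-stable subspace of $F^1$. Since $G=NM$, it is stable under $G$.

Write $\Lie(G_\CC)=\mathfrak{n}\oplus\mathfrak{n}'$ as a sum of two commuting ideals, with $\mathfrak{n}=\Lie(N_\CC)$. We claim that $\mathfrak{n}'$ preserves $F^1$. The projector $\mu$ onto $F^1$ along $\overline{F^1}$ belongs to $\Lie(G_\CC)$. Write $\mu=\mu_1+\mu_2$ with $\mu_1\in\mathfrak{n}$ and $\mu_2\in\mathfrak{n}'$; both are semisimple.

Decompose $H^1(A(\CC),\CC)$ into irreducible representations of $G_\CC$. Then $F^1$ is the sum of its intersections with the summands. Each summand has the form $W=W_1\otimes W_2$, where $\mathfrak{n}$ acts on $W_1$ and $\mathfrak{n}'$ acts on $W_2$. If $\mu_1$ and $\mu_2$ each had two distinct eigenvalues on $W$, then $\mu$ would have at least three. So one of them acts on $W$ as a scalar.

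If $\mu_2$ is a scalar, then $F^1\cap W$ has the form $F_1\otimes W_2$, which is $\mathfrak{n}'$-stable. If $\mu_1$ is a scalar, then $F^1\cap W$ has the form $W_1\otimes F_2$, which is $N$-stable. It is then equal to $U_\CC\cap W$, and so it is $G$-stable. This proves the claim.

Therefore $G(\CC)\cdot F^1=N(\CC)\cdot F^1$, and the proposition follows from (3) and (\ref{4.2}).
\end{proof}

\section{Main result on algebraic periods and applications}

We begin with the theorem stated in the introduction.

\begin{proof}[Proof of Theorem \ref{Th1}]
Suppose that $\Fil$ is algebraic. By Theorem \ref{Th2}, the complex Hodge subspace $F^1$ is stable under the Mumford--Tate group $M$. As $M$ is defined over $\Q$, it also preserves $\overline{F^1}$. Hence the homomorphism $h$ defining the Hodge structure takes its values in the centre of $M$. Since $M$ is the smallest $\Q$-group through which $h$ factors, it is commutative. So $A$ has complex multiplication.

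Conversely, let $E\subseteq\End^0(A)$ be commutative semisimple of dimension $2g$. Then $H^1_\dR(A/\Qb)$ is free of rank one over $E\otimes\Qb\cong\Qb^{2g}$. Its submodule $H^0(A,\Omega^1)$ is the kernel of an idempotent of $E\otimes\Qb$. As $E$ embeds into $\End^0(A_0)$, the subspace $\Fil$ is algebraic.
\end{proof}

The next theorem is the $p$-adic counterpart of the criterion of Ullmo and Yafaev \cite{UY}.

\begin{theorem}\label{Th3}
Let $Z\subseteq\mathbf{A}_g$ be an irreducible closed subvariety over $\Qb$. Let $s\in Z(\Qb)$ be a smooth point whose abelian variety $A$ has good reduction. Suppose that the crystalline period map sends a neighbourhood of $s$ in $Z(\Cp)$ into an $A_0$-rational subvariety of $\Gr(H)$ of dimension $\dim Z$. Then $Z$ is a special subvariety.
\end{theorem}

\begin{proof}
We use the notations of Section 4. The complex period map of $\mathbf{A}_g$ is an immersion, so $\dim Y\geq\dim Z$. By Lemma \ref{4.1}, the irreducible variety $Y_{\Cp}$ is contained in the given $A_0$-rational subvariety. It is therefore one of its irreducible components. So $\dim Y=\dim Z$, and $Y_{\Cp}$ is itself $A_0$-rational.

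It follows that the algebraic subspaces are Zariski dense in $Y_{\Cp}$. Their intersection is thus the intersection of all $W\in Y(\Cp)$, which is $U\otimes\Cp$ by Lemma \ref{4.1}. Hence $U\otimes\Cp$ is algebraic. By Theorem \ref{Th2}, $U\otimes\CC$ is stable under the Mumford--Tate group of $A$. Proposition \ref{4.3} shows that the smallest special subvariety containing $Z$ has dimension $\dim Z$, so it is equal to $Z$.
\end{proof}

\subsection{Application to $p$-adic uniformization}

We recall the setting of \cite{RZ} Chapters 5 and 6. Let $Sh$ be a Shimura variety of PEL type with connected group $G$, for which the uniformization theorem of the basic locus (\cite{RZ} Theorem 6.30) applies. Fix a basic point over $\Fb$, and let $I$ be the $\Q$-group of self-quasi-isogenies of the corresponding abelian variety with its additional structure. This group is an inner form of $G$. Let $\mathcal{M}$ be the generic fibre of the associated Rapoport--Zink space. After choosing a level structure away from $p$, we have two analytic maps
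$$Sh(\Cp)\xleftarrow{\ u\ }\mathcal{M}(\Cp)\xrightarrow{\ \pi\ }\check{X}(\Cp).$$
Here $u$ is the uniformization map, $\pi$ is the period map, and $\check{X}$ is a variety of parabolic subgroups of $I$. Both $Sh$ and $\check{X}$ are defined over $\Qb$.

\begin{theorem}\label{Th4}
For $x\in\mathcal{M}(\Cp)$, the points $u(x)$ and $\pi(x)$ are both defined over $\Qb$ if and only if $u(x)$ is a CM point.
\end{theorem}

\begin{proof}
CM points are defined over $\Qb$, so we can assume that $u(x)$ corresponds to an abelian variety $A_{/\Qb}$. By the construction of $u$, it has good reduction, and $x$ determines a quasi-isogeny between $A_0$ and the abelian variety at the fixed basic point. This identifies $I$ with a subgroup of the unit group of $\End^0(A_0)$. The Hodge filtration of $A$ is split by a cocharacter of $I_{\Cp}$, and $\pi(x)$ is its stabilizer. By Lemma \ref{1.2}, $\pi(x)$ is defined over $\Qb$ exactly when $\Fil$ is algebraic. Now apply Theorem \ref{Th1}.
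\end{proof}

For the modular curve, $\mathcal{M}$ is a union of Lubin--Tate discs, $\pi$ is the Gross--Hopkins map, and $\check{X}$ is the conic of the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. So $j(x)$ and $\pi(x)$ are both algebraic only at CM points. The theorem also covers the unitary Shimura varieties of \cite{RZ} Chapter 6 which are uniformized by Drinfeld spaces of any dimension.

\begin{remark}
The proof uses only the existence of a group $I$ as in Lemma \ref{1.2}. At a basic point of a Shimura variety of Hodge type, such a group is provided by Kisin, Madapusi Pera and Shin \cite{KMS}. Together with Lemma \ref{1.2}, their result also shows that special subvarieties satisfy the hypothesis of Theorem \ref{Th3} at their smooth points of basic reduction.
\end{remark}

For abelian varieties with real multiplication, one coordinate of the period point is enough. Suppose that $A_0$ is supersingular, so that $H=V\otimes\Cp$ as in Section 1. Suppose also that $\End^0(A)$ contains a totally real field $E$ of degree $g$. Then $V$ is the sum of two-dimensional eigenspaces $V_\sigma$, indexed by the embeddings $\sigma:E\rightarrow\Qb$. The subspace $\Fil$ meets $V_\sigma\otimes\Cp$ in a line, which defines a point $\tau_\sigma\in\mathbb{P}(V_\sigma)(\Cp)$.

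\begin{proposition}
If $A$ does not have complex multiplication, then none of the points $\tau_\sigma$ is defined over $\Qb$.
\end{proposition}

\begin{proof}
Suppose that $\tau_\sigma$ is defined over $\Qb$. Apply Theorem \ref{Th2} to the $\sigma$-eigenline of $H^0(A,\Omega^1)$. We find a line in the $\sigma$-eigenspace of $H^1(A(\CC),\CC)$ which is stable under the Mumford--Tate group $M$. Since $M$ is defined over $\Q$, the conjugates of this line under $\mathrm{Aut}(\CC)$ give a stable line in every eigenspace of $E$. As $M$ is reductive, each eigenspace is a sum of two stable lines. Hence $M$ is commutative.
\end{proof}

\subsection{Application to a problem of Jiang and Shankar}

Consider a generically ordinary curve in a GSpin Shimura variety in characteristic $p$. Jiang and Shankar prove in \cite{JS} that the $\Q_p$-space of formal special endomorphisms at a point of the curve is defined over a number field. This allows them to apply the subspace theorem to it.

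In the introduction of \cite{JS} they formulate the analogous statement in characteristic zero. Let $E$ be an elliptic curve over a number field $K$, with supersingular reduction at a place $v$ for which $K_v$ is the unramified quadratic extension of $\Q_p$. The $p$-divisible group of $E$ then has complex multiplication, and its endomorphisms span a plane in $\End(E_0)\otimes\Q_p$. They expect that this plane does not, in general, descend to a number field. We prove that it never does, unless $E$ itself has complex multiplication. The argument works in any dimension and for any local field.

\begin{proposition}
Let $A_{/\Qb}$ be an abelian variety of dimension $g$ with good reduction. Let $\Lambda\subseteq\End(A_0)\otimes\Q_p$ be a commutative semisimple subalgebra of dimension $2g$, whose action lifts up to isogeny to the $p$-divisible group of $A$ over a finite extension of $\Q_p$. If $\Lambda\otimes_{\Q_p}\Cp$ is spanned by elements of $\End(A_0)\otimes\Qb$, then $A$ has complex multiplication.
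\end{proposition}

\begin{proof}
Let $L$ be the fraction field of the Witt vectors of $\Fb$. Each field factor $\Lambda_i$ of $\Lambda$ cuts out a nonzero summand of the isocrystal of $A_0$. This summand is free over $\Lambda_i\otimes_{\Q_p}L$, because Frobenius permutes the factors of that algebra transitively. Comparing dimensions, we see that $H$ is free of rank one over $\Lambda\otimes\Cp\cong\Cp^{2g}$.

Since the action of $\Lambda$ lifts, it preserves $\Fil$. Hence $\Fil$ is the kernel of an idempotent $\epsilon\in\Lambda\otimes\Cp$. By hypothesis, the intersection $\Lambda'$ of $\Lambda\otimes\Cp$ with $\End(A_0)\otimes\Qb$ is a $\Qb$-form of the algebra $\Lambda\otimes\Cp$. So $\Lambda'\cong\Qb^{2g}$, and $\Lambda'$ contains all the idempotents, including $\epsilon$. Thus $\Fil$ is algebraic, and Theorem \ref{Th1} applies.
\end{proof}

Conversely, if the elliptic curve $E$ has complex multiplication, the plane above is $\End(E)\otimes\Q_p$, which descends to $\Q$. So the plane descends to a number field if and only if $E$ has complex multiplication.

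\begin{thebibliography}{99}
\bibitem{AF} G. Ancona and D. Fr\u{a}\c{t}il\u{a}, \emph{Algebraic classes in mixed characteristic and Andr\'e's $p$-adic periods}, arXiv:2207.09213.
\bibitem{An92} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.
\bibitem{An03} Y. Andr\'e, \emph{Period mappings and differential equations. From $\CC$ to $\Cp$}, MSJ Memoirs 12, 2003.
\bibitem{Be} P. Berthelot, \emph{Finitude et puret\'e cohomologique en cohomologie rigide}, Invent. Math. 128 (1997), 329--377.
\bibitem{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983), 159--199.
\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001), 161--221.
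\bibitem{Co} P. B. Cohen, \emph{Humbert surfaces and transcendence properties of automorphic functions}, Rocky Mountain J. Math. 26 (1996), 987--1001.
\bibitem{FP} C. Fuchs and D. H. Pham, \emph{The $p$-adic analytic subgroup theorem revisited}, $p$-Adic Numbers Ultrametric Anal. Appl. 7 (2015), 143--156.
\bibitem{GH} B. Gross and M. Hopkins, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994), 23--88.
\bibitem{Ha} R. Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968), 403--450.
\bibitem{Ho} S. Howe, \emph{Transcendence of the Hodge--Tate filtration}, J. Th\'eor. Nombres Bordeaux 30 (2018), 671--680.
\bibitem{HK} S. Howe and C. Klevdal, \emph{Admissible pairs and $p$-adic Hodge structures I: transcendence of the de Rham lattice}, arXiv:2308.11065.
\bibitem{JS} R. Jiang and A. N. Shankar, \emph{$S$-integrality for families of ordinary K3 surfaces and algebraicity theorems}, arXiv:2609.25703.
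\bibitem{KMS} M. Kisin, K. Madapusi Pera and S. W. Shin, \emph{Honda--Tate theory for Shimura varieties}, Duke Math. J. 171 (2022), 1559--1614.
\bibitem{Mo} B. Moonen, \emph{Linearity properties of Shimura varieties I}, J. Algebraic Geom. 7 (1998), 539--567.
\bibitem{Ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383; errata and addenda, 115 (1987), 397--398.
\bibitem{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton, 1996.
\bibitem{Sc} Th. Schneider, \emph{Arithmetische Untersuchungen elliptischer Integrale}, Math. Ann. 113 (1937), 1--13.
\bibitem{SW} H. Shiga and J. Wolfart, \emph{Criteria for complex multiplication and transcendence properties of automorphic functions}, J. Reine Angew. Math. 463 (1995), 1--25.
\bibitem{UY} E. Ullmo and A. Yafaev, \emph{A characterization of special subvarieties}, Mathematika 57 (2011), 263--273.
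\bibitem{Wu} G. W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. 129 (1989), 501--517.
\end{thebibliography}

\end{document}
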